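\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sC}{\mathsf C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cV}{\mathcal V}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Local universality for sparse random matrices with an arbitrary deterministic shift}
\author{Claude}
\date{Autonomous unpublished manuscript}

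\begin{document}

\begin{abstract}
The universality principle of Tao and Vu, extended to sparse matrices by Wood, concerns the global distribution of the eigenvalues of $M_n+X_n$, where $M_n$ is deterministic and $X_n$ has i.i.d.\ entries. We prove that the principle holds at the scale of individual eigenvalues. Let $M_n$ be any matrix with Hilbert--Schmidt norm $O(n)$, and let $X_n$ be a sparse or nonsparse random matrix built from any real or complex random variable with mean zero and variance one, with sparsity parameter at least $(\log n)^{C_0}/n$. Around all points of the bulk outside a set of vanishing area, the rescaled eigenvalues of $M_n+X_n$ converge in law to the Ginibre point process. The scaling is explicit and depends only on $M_n$. No normality, structure or operator norm bound is required of $M_n$.
\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be an $n$ by $n$ complex matrix with eigenvalues $\lambda_1,\dots,\lambda_n$. Its \emph{empirical spectral distribution} (ESD) is $\mu_A:=\frac1n\sum_j\delta_{\lambda_j}$. When the eigenvalues fill a region of the plane, neighbors lie about $n^{-1/2}$ apart, and a limit theorem for the ESD says nothing about this scale. To study it we define, for $z\in\C$ and $f>0$, the \emph{local eigenvalue process}
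\[
\xi_A(z,f):=\sum_{j=1}^n\delta_{\sqrt{nf}\,(\lambda_j-z)}.
\]
The basic example is the Ginibre matrix $W$, whose entries are independent standard complex Gaussians divided by $\sqrt n$. The process $\xi_W(0,1)$ converges in law to the \emph{Ginibre process} $\xi_{\rm Gin}$, the determinantal process with kernel $\pi^{-1}\exp(w\bar w'-|w|^2/2-|w'|^2/2)$ \cite{Ginibre}.

\subsection{Background: Global and local universality}

We work with the following ensemble.

\begin{definition}[Sparse matrix ensemble]
Let $x$ be a complex random variable with mean zero and variance one, and let $0<\rho\le1$ depend on $n$. Let $\mathbb I_\rho$ be a Bernoulli variable of mean $\rho$, independent of $x$. The \emph{sparse ensemble for $x$ and $\rho$} is the $n$ by $n$ matrix $X_n$ whose entries are independent copies of $\mathbb I_\rho x/\sqrt\rho$. The choice $\rho=1$ gives the nonsparse ensemble.
\end{definition}

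Tao and Vu \cite{TVK} proved that, for $\rho=1$, the asymptotic ESD of a deterministic matrix plus $X_n$ does not depend on $x$. Wood showed that it does not depend on the sparsity either.

\begin{theorem}[Sparse universality principle {\cite[Theorem 1.5]{Wood}}]\label{wood}
Let $\rho=n^{-1+\alpha}$ with $0<\alpha\le1$ fixed. Let $X_n$ and $Y_n$ be the sparse and nonsparse ensembles for $x$, and let $M_n$ be deterministic with
\begin{equation}\label{HS}
\sup_n n^{-2}\|M_n\|_2^2<\infty .
\end{equation}
Then $\mu_{(M_n+X_n)/\sqrt n}-\mu_{(M_n+Y_n)/\sqrt n}$ tends to zero in probability.
\end{theorem}

For $M_n=0$ the limit is the circular law. It has since been established for $n\rho\gg\log^2n$ by Basak and Rudelson \cite{BR}, and for $n\rho\to\infty$ by Rudelson and Tikhomirov \cite{RT} and by Sah, Sahasrabudhe and Sawhney \cite{SSS}.

The known local results are far more restrictive. For nonsparse matrices with $M_n=0$, Tao and Vu \cite{TVlocal} obtained Ginibre statistics when four moments match those of a Gaussian. The matching condition was removed in the bulk by Maltsev and Osman \cite{MO} for complex entries, and by Osman \cite{Oreal} and Dubova and Yang \cite{DY} for real entries. In the sparse case, He \cite{He} proved edge universality for directed Erd\H os--R\'enyi graphs. The closest result to ours is Osman's bulk universality theorem \cite{Osparse}, which assumes $M_n=0$, $n\rho\ge n^\varepsilon$, $\E x^2=0$ and finiteness of all moments; a version with $4+\varepsilon$ moments is deduced for nonsparse matrices. With a shift, edge universality for nonsparse matrices is due to Campbell, Cipolloni, Erd\H os and Ji \cite{CCEJ}. Bulk statistics with a shift have been computed for Gaussian noise, under conditions on $M_n$, in \cite{Zhang,ASS}. For recent progress on the Hermitian side, see \cite{HK}.

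\subsection{New results for sparse random matrices}

We prove local universality under the hypotheses of Theorem \ref{wood}, and for much sparser matrices. The statement needs a description of the bulk. Write $\av T:=\frac1n\tr T$.

\begin{definition}[Bulk and density]\label{bulk}
Given an $n$ by $n$ matrix $M$ and $z\in\C$, put $Y_0:=M-z$ and
\[
g(y):=\av{(Y_0Y_0^*+y)^{-1}},\qquad y>0.
\]
Let $m=m(z)$ be the positive solution of $g(m^2)=1$, with $m:=0$ if there is none. For $\kappa>0$ the \emph{bulk} is
\[
\cD_\kappa:=\{z:|z|\le1/\kappa,\ m(z)\ge\kappa\}.
\]
On the bulk, with $H:=(Y_0Y_0^*+m^2)^{-1}$ and $\tilde H:=(Y_0^*Y_0+m^2)^{-1}$, set
\begin{equation}\label{fdef}
f(z):=m^2\av{H\tilde H}+\frac{|\av{H^2Y_0}|^2}{\av{H^2}}.
\end{equation}
\end{definition}

The function $f/\pi$ is known to be the bulk density of the Brown measure of $M$ plus a free circular element \cite{Zhong}, although we do not use this. For $M=0$ one has $m^2=1-|z|^2$ and $f=1$. Let $\dist$ be a bounded metric for convergence in law of point processes.

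\begin{theorem}[Ginibre statistics for shifted sparse matrices]\label{main}
There is an absolute constant $C_0$ with the following property. Let $x$ be any complex random variable with mean zero and variance one, let $(\log n)^{C_0}/n\le\rho\le1$, and let $X_n$ be the sparse ensemble for $x$ and $\rho$. Let $M_n$ be deterministic and satisfy \eqref{HS}. Define $\cD_\kappa$ and $f$ from $M=M_n/\sqrt n$. Then for every $\kappa>0$,
\[
\lim_{n\to\infty}\int_{\cD_\kappa}\dist\bigl(\xi_{(M_n+X_n)/\sqrt n}(z,f(z)),\ \xi_{\rm Gin}\bigr)\,dz=0 .
\]
\end{theorem}

The distance is inside the integral. Thus the convergence holds at each individual point $z$ outside a deterministic set whose area tends to zero. Since $f$ depends only on $M_n$, the triangle inequality gives the local form of Theorem \ref{wood}.

\begin{corollary}[Local universality principle]
Let $X_n$ and $Y_n$ be two ensembles as in Theorem \ref{main}, with possibly different $x$ and $\rho$. Then
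\[
\int_{\cD_\kappa}\dist\bigl(\xi_{(M_n+X_n)/\sqrt n}(z,f(z)),\ \xi_{(M_n+Y_n)/\sqrt n}(z,f(z))\bigr)\,dz\to0 .
\]
\end{corollary}

\begin{remark}
Some exceptional points must be allowed. If $M_n$ and $x$ are real, the local process at a real point is symmetric under conjugation, so it cannot converge to $\xi_{\rm Gin}$. Our proof bounds the area of the exceptional set but does not identify it. In this respect, and because it gives convergence in law rather than convergence of correlation functions, the conclusion is weaker than that of \cite{Osparse} in the cases treated there.
\end{remark}

\begin{remark}
Theorem \ref{general} below places no restriction on the largest $n/20$ singular values of the shift. It therefore also covers noncentered matrices, such as the adjacency matrix of a directed Erd\H os--R\'enyi graph with $(\log n)^{C_0}/n\le\rho\le1/2$.
\end{remark}

\subsection{Further directions}

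It would be interesting to know whether the exceptional set is essentially a line, and to find the statistics on that line. We have not optimized $C_0$. The condition $n\rho\to\infty$ may suffice, but our argument adds up errors over $\log n$ dyadic scales and does not reach it. One can also ask for a version of Theorem \ref{main} in which the noise is polynomially small compared with the shift.

\subsection{Definitions of convergence and notation}

Point processes carry the vague topology. An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability $O(n^{-D})$ for every $D$. We write $\|\cdot\|$ for the operator norm, $\|\cdot\|_2$ for the Hilbert--Schmidt norm, $\bar T$ for the entrywise conjugate of $T$, and $dz$ for area. Singular values are listed in \emph{increasing} order, $\sigma_1\le\dots\le\sigma_n$. Multiplicative constants $c,C$ may depend on fixed parameters such as $\kappa$. Constants in exponents are absolute.

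Put $\ell:=\log n$. We fix a sequence of powers of $\ell$,
\[
\ell,\quad \eta_0^{-1},\quad K_0,\quad K_1,\quad K_2,\quad K_3,\quad q,
\]
in which each term is a sufficiently large absolute power of the one before. We also set
\[
N:=\lfloor K_0^2\rfloor,\qquad t:=K_2/n,\qquad \eta_*:=1/(nK_0).
\]

\subsection{Paper outline}

We follow the familiar plan of a local law, universality for a small Gaussian component, and a comparison argument \cite{EY}. Section \ref{Smain} reduces the theorem to four propositions. Section \ref{Slocal} proves a weak local law by a standard cumulant expansion; see \cite{EKS} for this method with general shifts.

The main difficulty is that the weak local law has only a polylogarithmically small error, while the eigenvalue density at scale $n^{-1/2}$ is a Laplacian of a log-determinant. The multi-resolvent laws of \cite{Osparse} handle this for $M_n=0$. In Section \ref{Sdensity} we instead replace $z$ by a $2$ by $2$ Jordan block. The weak law for the enlarged matrix carries a lower bound on the density from large scales to small ones, and conservation of mass supplies the upper bound.

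Section \ref{Sgauss} treats the Gaussian component, using convexity and stochastic monotonicity in place of the integral formulas of \cite{MO}. Conditioning on distant points is an idea from \cite{BEY}; at the hard edge it was studied in \cite{MS}. Section \ref{Scompare} removes the Gaussian component by interpolation, as in \cite{HLY}. The case $\E x^2\ne0$ needs a two-resolvent estimate there, related to those in \cite{CES}. The Appendix contains three auxiliary lemmas.

\section{Proof of Theorem \ref{main}}\label{Smain}

\subsection{Reduction to bounded entries}

From now on all matrices are normalized, so that the noise has variance about $1/n$.

\begin{definition}
A pair $(M,X)$ is \emph{admissible} if the following hold for a fixed constant $C_*$.
\begin{enumerate}
\item $M$ is deterministic, and at most $n/20$ of its singular values exceed $C_*$.
\item The entries of $X$ are independent and centered, with $|X_{ij}|\le C_*/q$ and $\E|X_{ij}|^2\le2/n$.
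\item For some $\varpi\in\C$ with $|\varpi|\le1$, the numbers $|\E|X_{ij}|^2-1/n|+|\E X_{ij}^2-\varpi/n|$ have all row and column sums at most $C_*/q$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{general}
If $(M,X)$ is admissible, then $\int_{\cD_\kappa}\dist(\xi_{M+X}(z,f(z)),\xi_{\rm Gin})\,dz\to0$.
\end{theorem}

We record some properties of Definition \ref{bulk}. By (1) and $-g'\ge g^2$, the function $g'$ is bounded and bounded away from zero on compact subsets of $(0,\infty)$. Also $m\le1$. On $\cD_\kappa$, the terms in \eqref{fdef} are normalized traces of products of bounded resolvents. Hence $m$ and $f$ are Lipschitz there, both in $z$ and in $M$ for the norm $n^{-1/2}\|\cdot\|_2$, and a neighborhood of $\cD_\kappa$ of fixed width lies in $\cD_{\kappa/2}$. Finally $c\le f\le C$. The lower bound holds because $H$ and $\tilde H$ each dominate a constant times a projection of rank at least $19n/20$.

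\begin{proof}[Proof of Theorem \ref{main}, given Theorem \ref{general}]
Choose $C_0$ so that $n\rho\ge q^4$. Call a position \emph{heavy} if $\mathbb I_\rho=1$ and $|x|>q$ there. This has probability at most $q^{-2}$, so w.o.p.\ each row and column has at most $2n/q^2$ heavy positions. Condition on these positions and on their values.

The other entries of $X_n/\sqrt n$ are i.i.d., bounded by $q/\sqrt{n\rho}\le1/q$, with mean $O(1/(q\sqrt n))$ and variance $v^2/n$, where $v\to1$. The heavy entries have expected squared Hilbert--Schmidt norm $n\E(|x|^2;|x|>q)=o(n)$. Move the heavy entries and the means into the shift. This gives
\[
(M_n+X_n)/\sqrt n=v(M+X),
\]
where, with probability $1-o(1)$, the pair $(M,X)$ is admissible and $\|M-M_n/\sqrt n\|_2^2=o(n)$. Apply Theorem \ref{general} with $\kappa/2$ and substitute $z/v$ for $z$. By the Lipschitz bounds, the resulting normalization differs from that in Theorem \ref{main} by a factor $1+o(1)$, which does not affect the limit.
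\end{proof}

\subsection{Four propositions}

Fix an admissible pair. For $Y=Y(z):=M+X-z$ and $\eta>0$, define
\[
\sA:=\eta(YY^*+\eta^2)^{-1},\qquad \sB:=\eta(Y^*Y+\eta^2)^{-1},\qquad \sC:=Y^*(YY^*+\eta^2)^{-1},
\]
\[
\Phi_\eta(z):=\log\det(YY^*+\eta^2),\qquad f_\eta(z):=\av{\sA\sB}.
\]
Differentiation, together with the behavior of $\Phi_\eta$ at infinity, gives
\begin{equation}\label{mass}
\partial_z\partial_{\bar z}\Phi_\eta=nf_\eta\ge0,\qquad \int_\C f_\eta\,dz=\pi .
\end{equation}
Thus $f_\eta/\pi$ is a smoothed eigenvalue density. Note that $\av\sA=\av\sB$, and that $\sA$ and $\sB$ change by a factor of at most $2$, as quadratic forms, when $\eta$ does.

\begin{proposition}[Weak local law]\label{Plocal}
W.o.p., for all $z\in\cD_\kappa$ and $K_0/n\le\eta\le2$,
\[
\max_i(\sA_{ii}+\sB_{ii})\le C,\qquad \av\sA\ge c .
\]
Moreover $\av\sA=m(z)+O(\eta+K^{-1/20})$ whenever $K\in\{K_0,\dots,K_3\}$ and $\eta\ge K/n$.
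\end{proposition}

\begin{proposition}[Density at small scales]\label{Pdensity}
Let
\[
e_\eta(z):=|f_\eta(z)-f(z)|+n^{-1}\|\sA^{1/2}\sB^{1/2}\|^2 .
\]
W.o.p., $\int_{\cD_\kappa}e_\eta\,dz=o(1)$ uniformly for $K_0/n\le\eta\le\eta_0$.
\end{proposition}

Let $W$ be a Ginibre matrix independent of $X$, and put
\[
X^{(u)}:=\sqrt{1-u}\,X+\sqrt u\,W,\qquad 0\le u\le t .
\]
Truncating the entries of $W$ at modulus $\ell^2/\sqrt n$ shows that $(M,X^{(u)})$ and $(0,W)$ agree w.o.p.\ with admissible pairs. Both propositions above therefore apply to them.

\begin{proposition}[A small Gaussian component]\label{Pgauss}
Let $z_n\in\cD_\kappa$, and form all quantities with $X^{(t)}$ in place of $X$.
\begin{enumerate}
\item[(i)] The variable $1/(n\sigma_1(Y(z_n)))$ is bounded in probability.
\item[(ii)] Let $\eta=N/n$, and suppose that for every integer $L\ge1$,
\begin{equation}\label{hyp}
e_{\eta/L}(z_n)+\int_{|w|<L}e_\eta(z_n+w/\sqrt n)\,dw\to0\quad\text{in probability}.
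\end{equation}
Then $\xi_{M+X^{(t)}}(z_n,f(z_n))$ converges in law to $\xi_{\rm Gin}$.
\end{enumerate}
\end{proposition}

\begin{proposition}[Comparison]\label{Pcompare}
For each $\delta>0$ there are deterministic sets $\mathcal B_n$ of area at most $\delta$ such that the following holds for all $z_n\in\cD_\kappa\setminus\mathcal B_n$. Let $h:\mathbb R\to\mathbb R$ be bounded with three bounded derivatives. Let $\nu_n$ be signed measures of bounded total variation on $\{|w|\le L\}\times\{\eta_*,2\eta_*\}$, with $L$ fixed, and put
\[
F(X):=h\Bigl(\int\Phi_\eta(z_n+w/\sqrt n)\,\nu_n(dw,d\eta)\Bigr).
\]
Then $\E F(X)-\E F(X^{(t)})\to0$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{general}]
Fix $\delta>0$. Use Proposition \ref{Pdensity} with $\kappa/2$, Proposition \ref{Pcompare}, \eqref{mass}, Fubini's theorem and Markov's inequality. They show that, after removing from $\cD_\kappa$ a set of area at most $\delta$, every sequence $z_n$ of remaining points has three properties. It satisfies \eqref{hyp}. The conclusion of Proposition \ref{Pcompare} holds. And for each $L$, and for both $X$ and $X^{(t)}$,
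\begin{equation}\label{tight}
\int_{|w|<L}f_{\eta_*}(z_n+w/\sqrt n)\,dw\quad\text{is bounded in probability}.
\end{equation}
It suffices to prove convergence in law along every such sequence. Below, $\Phi_\eta$ is viewed as a function of $w$ through $z=z_n+w/\sqrt n$.

For fixed $w$, Proposition \ref{Plocal} at $\eta=K_0/n$ gives, w.o.p.,
\[
0\le\Phi_{\eta_*}-\Phi_0\le\eta_*^2\sum_a\sigma_a^{-2}\le C\eta_*^2\bigl(K_0\sigma_1^{-2}+n^2/K_0\bigr).
\]
For $X^{(t)}$ this tends to zero in probability, by Proposition \ref{Pgauss}(i). Written as sums over singular values, $\Phi_{\eta_*}-\Phi_0$ tends to zero if and only if $\Phi_{2\eta_*}-\Phi_{\eta_*}$ does. Proposition \ref{Pcompare} therefore gives the same conclusion for $X$. So for both matrices $\Phi_{\eta_*}-\Phi_0\to0$ in measure on each disk, in probability.

We upgrade this to local $L^1$ convergence. Let $p$ be the logarithmic potential of the Laplacian of $\Phi_{\eta_*}$ restricted to the disk, so that $\Phi_{\eta_*}-p$ is harmonic there. By \eqref{tight} we may assume that this Laplacian has bounded mass. Then $p$ is bounded above and bounded in $L^2$. The function $\Phi_0-\Phi_{\eta_*}+p$ is subharmonic, is at most $p$, and does not tend to $-\infty$ along any subsequence. Subharmonic functions that are uniformly bounded above, with no subsequence tending to $-\infty$, are relatively compact in $L^1_{\rm loc}$ \cite[Theorem 4.1.9]{Hor}. The same applies to $p$. Hence $\Phi_{\eta_*}-\Phi_0\to0$ in $L^1_{\rm loc}$, in probability.

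For smooth $\phi$ of compact support and $\phi_n(w):=\phi(\sqrt{f(z_n)}\,w)$, it follows that
\[
\int\phi\,d\xi(z_n,f(z_n))=\frac1{4\pi}\int\Phi_0\,\Delta\phi_n\,dw=\frac1{4\pi}\int\Phi_{\eta_*}\Delta\phi_n\,dw+o(1)
\]
in probability, for both matrices. By Proposition \ref{Pgauss}(ii), this converges in law to $\int\phi\,d\xi_{\rm Gin}$ for $X^{(t)}$. By Proposition \ref{Pcompare}, the same is true for $X$.
\end{proof}

\section{Proof of Proposition \ref{Plocal}}\label{Slocal}

We treat $Y$ together with an enlarged matrix that is needed in Section \ref{Sdensity}. Let either
\[
k=1,\ s=0,\ \cY:=Y,\qquad\text{or}\qquad k=2,\ 0\le s\le1,\ \cY:=\begin{pmatrix}Y&-s\\0&Y\end{pmatrix}.
\]
Let $\cY_0$ be the same matrix with $X=0$. Define $\sA_s,\sB_s,\sC_s$ from $\cY$ as $\sA,\sB,\sC$ were defined from $Y$. We regard them as $n$ by $n$ arrays of $k$ by $k$ blocks, and $\av\cdot$ denotes the average of the diagonal blocks, a $k$ by $k$ matrix. Put
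\[
R:=\begin{pmatrix}\eta&\cY\\-\cY^*&\eta\end{pmatrix}^{-1}=\begin{pmatrix}\sA_s&-\sC_s^*\\ \sC_s&\sB_s\end{pmatrix},\qquad
\hat R:=\begin{pmatrix}\eta+\av{\sB_s}&\cY_0\\-\cY_0^*&\eta+\av{\sA_s}\end{pmatrix}^{-1}.
\]
Let $\mathcal K$ be the part of $R^{-1}$ that is linear in $X$ and $X^*$, and let $\mathcal S:=\av{\sB_s}\oplus\av{\sA_s}$, acting blockwise. Then
\begin{equation}\label{resid}
R=\hat R-\hat R(\mathcal K-\mathcal S)R .
\end{equation}
The matrix $R$ is normal. With $|R|:=(RR^*)^{1/2}$, the spectral theorem gives
\begin{equation}\label{ward}
RR^*=\eta^{-1}(\sA_s\oplus\sB_s),\qquad |R|\le C+C\sum_{\eta'}\sA_s(\eta')\oplus\sB_s(\eta'),
\end{equation}
where $\eta'$ runs over the scales $2^j\eta\le2$, $j\ge0$. We say that $\cY$ is \emph{$c_0$-regular down to $\eta$} if the eigenvalues of $\av{\sA_s}$ and $\av{\sB_s}$ lie in $[c_0,1/c_0]$ at all of these scales.

In the next two lemmas $c_0\in(0,1)$ is fixed, $K\in\{K_0,\dots,K_3\}$, and $K/n\le\eta\le2$. We use a case of the large deviation bound \cite[Lemma 3.8]{EKYY}. Let $x$ be a row vector with independent centered coordinates, $|x_j|\le C_*/q$ and $\E|x_j|^2\le2/n$. If $T$ is deterministic with $\max|T_{jl}|\le C$ and $\|T\|_2^2\le Cn^2/K$, then
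\begin{equation}\label{LD}
\Pr\bigl(|xTx^*-\E\,xTx^*|>C'K^{-1/6}\bigr)\le\exp(-K^{1/7}).
\end{equation}

\begin{lemma}[Diagonal entries]\label{Ldiag}
Outside an event of probability $n^C\exp(-K^{1/7})$, the following holds. If $\cY$ is $c_0$-regular down to $\eta$, then all diagonal blocks of $\sA_s$ and $\sB_s$ have norm at most $2/c_0$ at every scale $2^j\eta\le2$.
\end{lemma}

\begin{proof}
The claim is trivial at the largest scale. By downward induction we may assume the bound $4/c_0$ at the current scale, which we again call $\eta$.

Fix $i$, let $r$ consist of the $k$ rows of $\cY$ with index $i$, and let $\sB^\circ$ be the analog of $\sB_s$ with these rows deleted. Then $\sB^\circ\ge\sB_s$ and $\tr(\sB^\circ-\sB_s)\le k/\eta$. Schur's formula gives
\[
((\sA_s)_{ii})^{-1}=\eta+r\sB^\circ r^*.
\]
Let $J:=\{j:\|\sB^\circ_{jj}\|\le5/c_0\}$. Condition on the other rows of $X$ and on $X_{ij}$ for $j\notin J$. Then $r=x\otimes I_k+y$, where $x=(X_{ij})_{j\in J}$ and $y$ is fixed.

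Let $\Pi$ be the projection onto the range of $(\sB^\circ)^{1/2}y^*$, and put $\sB':=(\sB^\circ)^{1/2}(1-\Pi)(\sB^\circ)^{1/2}$. Then
\[
r\sB^\circ r^*\ge(x\otimes I_k)\sB'(x\otimes I_k)^*,\qquad 0\le\sB'\le\sB^\circ,\qquad \tr(\sB^\circ-\sB')\le k/\eta .
\]
The restriction of $\sB'$ to $J$ has bounded entries and norm at most $1/\eta$. Its squared Hilbert--Schmidt norm is therefore $O(n/\eta)$, and \eqref{LD} applies. Under the induction hypothesis $J$ omits only $O(1/\eta)$ indices, so
\[
\sum_{j\in J}\E|X_{ij}|^2\,\sB'_{jj}\ge\av{\sB_s}-O(1/K).
\]
Hence $r\sB^\circ r^*\ge c_0/2$. The blocks of $\sB_s$ are bounded in the same way, by deleting columns.
\end{proof}

Write $\partial,\bar\partial$ for the complex derivatives in $X_{ij}$. Taylor's theorem gives
\begin{equation}\label{cum}
\E X_{ij}G=\E|X_{ij}|^2\,\E\bar\partial G+\E X_{ij}^2\,\E\partial G+O\Bigl(\frac1{nq}\,\E\sup|D^2G|\Bigr).
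\end{equation}
Here $D^2$ denotes second derivatives in $X_{ij}$, and the supremum is over the values of $X_{ij}$ of modulus at most $C_*/q$.

\begin{lemma}[Self-consistent equation]\label{Lsce}
Let $T$ be deterministic with $\|T\|\le1$. W.o.p., if $\cY$ is $c_0$-regular down to $\eta$, then $|n^{-1}\tr T(R-\hat R)|\le2K^{-1/20}$.
\end{lemma}

\begin{proof}
Let $\chi$ be a product, over the scales $2^j\eta$, of smooth cutoffs in $\av{\sA_s}$ and $\av{\sB_s}$. We choose it equal to $1$ on $c_0$-regular matrices and zero unless the matrix is $c_0/2$-regular. Put
\[
D:=\chi\,\Re\, n^{-1}\tr T(R-\hat R).
\]
By \eqref{ward}, $|D|\le C\ell$.

Changing one entry of $X$ changes $R$ by bounded rank, and so changes $\av{\sA_s}$ and $\av{\sB_s}$ by $O(1/K)$. Thus only $c_0/3$-regular matrices contribute to the terms below. For these, off the exceptional event of Lemma \ref{Ldiag}, we have three estimates.

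(a) By \eqref{ward}, $|R|_{xx}\le C\ell$ and $\|Re_x\|^2\le C/\eta$ for every coordinate $x$. In particular all entries of $R$ are $O(\ell)$, and $\|R\|_2^2\le Cn/\eta$.

(b) The first two derivatives in $X_{ij}$ of $n^{-1}\tr T'R$, for bounded $T'$, are $O(\ell/K)$. The same is true, up to a factor $\ell^C$, of $\chi$, of $D$, and of the entries of $\av{\sA_s}$ and $\av{\sB_s}$.

(c) We have $|(RT\hat R)_{xy}|\le C\ell^{1/2}v_y$, where $n^{-1}\sum_yv_y^2\le C\ell$. Indeed, take $v_y=\||R|^{1/2}T\hat Re_y\|$ and use $\tr|R|\le Cn\ell$. The matrix $\hat R$ is a bounded analytic function of the $2k^2$ entries of $\av{\sA_s}$ and $\av{\sB_s}$ in a neighborhood of their regular range. By Cauchy's formula, $v_y$ may be enlarged so that the bound holds uniformly over this range, and also for the first two derivatives of $\hat R$ in these parameters.

Since $\ell/q\to0$, the resolvent series shows that the resulting entrywise bounds persist under the supremum in \eqref{cum}.

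Let $0\le\lambda\le K^{1/10}$. By \eqref{resid},
\[
\E De^{\lambda D}=-\Re\,\E\bigl[\chi e^{\lambda D}\,n^{-1}\tr T\hat R(\mathcal K-\mathcal S)R\bigr].
\]
Apply \eqref{cum}, and its conjugate, to each entry of $\mathcal K$. There are four kinds of terms; the bounds listed are multiplied by $\E e^{\lambda D}$.
\begin{itemize}
\item The derivative falls on $R$ and produces a diagonal block of $\sA_s$ or $\sB_s$. These terms cancel $\mathcal S$, up to $O(\ell^C/q)$, by admissibility and (c).
\item The derivative falls on $R$ with weight $\E X_{ij}^2$ or its conjugate. Both resulting factors are entries between row $i$ and column $j$. By Cauchy--Schwarz the sum is $O(n^{-2}\|R\|_2^2)=O(1/K)$.
\item The derivative falls on $\chi$, $e^{\lambda D}$ or $\hat R$. By (b) and (c) the sum is $O(\ell^C(1+\lambda)/K)$.
\item The remainders in \eqref{cum} sum to $O(\ell^C(1+\lambda)^2/q)$, by (a)--(c).
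\end{itemize}
The exceptional event contributes at most $n^Ce^{C\ell\lambda}\exp(-K^{1/7})$, which is negligible compared with $\E e^{\lambda D}\ge e^{-C\ell\lambda}$. Hence $\frac d{d\lambda}\log\E e^{\lambda D}\le K^{-1/2}$. Taking $\lambda=K^{1/10}$ gives $\Pr(D\ge K^{-1/20})\le e\cdot\exp(-K^{1/20})$. Now replace $T$ by $-T$ and by $\pm\sqrt{-1}\,T$.
\end{proof}

All quantities above are Lipschitz in $(z,\eta,s)$ with constant $n^C$. By a net argument, both lemmas hold w.o.p.\ simultaneously for all parameters in the stated ranges with $z$ bounded, after adjusting constants.

\begin{proof}[Proof of Proposition \ref{Plocal}]
Take $k=1$. The function $\alpha\mapsto g(\alpha^2)+\eta/\alpha$ is decreasing, with derivative bounded away from zero on compact sets. It equals $1$ at a unique point $\alpha_\eta$, and $m\le\alpha_\eta\le m+C\eta$. Moreover
\[
\alpha_\eta-\eta=\alpha_\eta g(\alpha_\eta^2)\in[c_1,1],
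\]
where $c_1>0$ depends only on $\kappa$ and $C_*$. W.o.p.\ $\|X\|_2^2\le3n$, so after decreasing $c_1$ we also have $\av\sA\ge c_1$ for $1\le\eta\le2$.

Put $c_0:=c_1/8$, and suppose $Y$ is $c_0$-regular down to $\eta\ge K/n$. Let $\alpha:=\eta+\av\sA$. Lemma \ref{Lsce} gives $\av\sA=\alpha g(\alpha^2)+O(K^{-1/20})$. Dividing by $\alpha$ shows that $\alpha=\alpha_\eta+O(K^{-1/20})$. So $\av\sA\in[c_1/2,2]$, and regularity extends to $\eta/2$. Induction and Lemma \ref{Ldiag} complete the proof.
\end{proof}

\section{Proof of Proposition \ref{Pdensity}}\label{Sdensity}

Take $k=2$ and put $\theta:=\eta_0^{1/4}$. We work on the event where the results of Section \ref{Slocal} hold on $\cD_{\kappa/2}$ with $K=K_0$. The rest of the argument is deterministic. Recall that $K_0^{-1/20}$ is smaller than a high power of $\eta_0$.

\subsection{The enlarged matrix}

Let $\tilde\sA:=(\sA^{-1}+s^2\sB)^{-1}$ and $\tilde\sB:=(\sB^{-1}+s^2\sA)^{-1}$. Block inversion gives
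\begin{equation}\label{blocks}
\sA_s=\begin{pmatrix}\tilde\sA&s\tilde\sA\sC\\ s\sC^*\tilde\sA&\sA+s^2\sC^*\tilde\sA\sC\end{pmatrix},\qquad
\sB_s=\begin{pmatrix}\sB+s^2\sC\tilde\sB\sC^*&s\sC\tilde\sB\\ s\tilde\sB\sC^*&\tilde\sB\end{pmatrix},
\end{equation}
and the lower left block of $\sC_s$ is $-s\sB\tilde\sA$. It also gives
\[
\Psi(\eta,s):=\frac1n\log\det(1+s^2\sA\sB)=\frac1n\bigl(\log\det(\cY\cY^*+\eta^2)-2\Phi_\eta\bigr).
\]
Consequently
\begin{equation}\label{dPsi}
\partial_\eta\Psi=2\tr\av{\sA_s}-4\av\sA,\qquad \av{\sB\tilde\sA}\le s^{-2}\Psi\le f_\eta,
\end{equation}
and $s^{-2}\Psi$ is decreasing in $s$. The last three facts follow from concavity in $s^2$.

Put $\omega:=s^2f_\eta/\eta$. We have $0\le\sA-\tilde\sA\le s^2\sA\sB\sA$ and $\sC\sC^*\le\sB/\eta$, and the same with the roles of $\sA$ and $\sB$ exchanged. So the diagonal entries of $\av{\sA_s}$ and $\av{\sB_s}$ are within $\omega$ of $\av\sA$. The identity $\sC\sA=\sB\sC$ gives
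\[
\tr\sC\tilde\sA=\tr\sB\sC(1+s^2\sB\sA)^{-1}=\tr\sC\tilde\sB .
\]
Thus $\av{\sA_s}$ and $\av{\sB_s}$ have the same upper right entry $y$. By Cauchy--Schwarz, $|y|^2\le\omega\av\sA$. In particular,
\begin{equation}\label{ab}
\av{\sA_s}-\av{\sB_s}=O(\omega),\qquad \av{\sA_s}-\av\sA I_2=O(\omega+\sqrt\omega).
\end{equation}

Call $z\in\cD_{\kappa/2}$ \emph{good} if $f_\eta(z)\le\theta^{-1/4}$ for all $K_0/n\le\eta\le2$. Apply Markov's inequality and \eqref{mass} at each dyadic scale. This shows that the other points have total area $O(\ell\theta^{1/4})=o(1)$. If $z$ is good and $s^2=\theta\eta$, then $\omega\le\theta^{3/4}$ at scale $\eta$ and at every larger scale. By \eqref{ab}, $\cY$ is then regular down to $\eta$, and Lemma \ref{Lsce} applies.

\subsection{The initial scale}

\begin{lemma}\label{Linit}
Let $\eta=\eta_0$. For good $z$ and $s^2=\theta\eta_0$, we have $\av{\sB\tilde\sA}=f(z)+o(1)$. For every $z\in\cD_{\kappa/2}$, we have $f_{\eta_0}(z)=f(z)+o(1)$.
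\end{lemma}

\begin{proof}
Let $\sA^0=mH$, $\sB^0=m\tilde H$ and $\sC^0=Y_0^*H$. These are the blocks of
\[
R^0:=\begin{pmatrix}m&Y_0\\-Y_0^*&m\end{pmatrix}^{-1},
\]
and
\begin{equation}\label{stoch}
\av{(\sA^0)^2}+\av{(\sC^0)^*\sC^0}=\av H=1 .
\end{equation}
By \eqref{ab}, the matrices $\eta+\av{\sA_s}$ and $\eta+\av{\sB_s}$ equal $mI_2+o(1)$.

The entries of $\hat R$ that connect the two copies of $\C^n$ in $\cY$ vanish when $y=s=0$. We expand them to first order in $y$ and $s$. The $(1,2)$ component of the perturbation of $\hat R^{-1}$ is $\left(\begin{smallmatrix}y&-s\\0&y\end{smallmatrix}\right)$, and the $(2,1)$ component is $\left(\begin{smallmatrix}\bar y&0\\s&\bar y\end{smallmatrix}\right)$. Apply Lemma \ref{Lsce}, whose error is $o(s)$, to the upper right entry of $\av{\sA_s}$ and the lower left entry of $\av{\sC_s}$. This gives
\begin{align*}
y&=y\av{(\sC^0)^*\sC^0-(\sA^0)^2}+s\av{\sA^0\sC^0}+o(|y|+s),\\
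s\av{\sB\tilde\sA}&=s\av{\sA^0\sB^0}+2\bar y\av{\sA^0\sC^0}+o(|y|+s).
\end{align*}
By \eqref{stoch}, the first line says that $y=s\av{\sA^0\sC^0}/(2m^2\av{H^2})+o(s)$. Substituting into the second line gives \eqref{fdef}.

For the second statement, repeat the argument with $s=\eta_0^4$. Since $f_\eta\le\eta^{-2}$, we now have $\omega=o(1)$ at all scales $\eta\ge\eta_0$, for every $z$. Also $\av{\sB\tilde\sA}=f_{\eta_0}+O(s^2\eta_0^{-4})$.
\end{proof}

\subsection{Passing to small scales}

\begin{lemma}\label{Lflow}
If $z$ is good, $K_0/n\le\eta\le\eta_0$ and $s^2=\theta\eta$, then $\partial_\eta\Psi=O(\theta^{3/2})$.
\end{lemma}

\begin{proof}
Write $a=\av{\sA_s}$ and $b=\av{\sB_s}$. Setting $\eta=s=0$ in $\hat R$, with $a$ and $b$ kept fixed, changes $\hat R$ by $O(\theta^2)$. Its upper left block then becomes $(b+Y_0Y_0^*\otimes a^{-1})^{-1}$. So Lemma \ref{Lsce} gives
\[
a=a^{1/2}g(a^{1/2}ba^{1/2})a^{1/2}+O(\theta^2).
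\]
Thus both eigenvalues of $a^{1/2}ba^{1/2}$ are $m^2+O(\theta^2)$, which means that $b=m^2a^{-1}+O(\theta^2)$.

By \eqref{ab}, the eigenvalues $a_1,a_2$ of $a$ satisfy $a_j-m^2/a_j=O(\theta^{3/4})$, and hence $a_j-m=O(\theta^{3/4})$. Since $\cY$ is square, $\tr a=\tr b$. Therefore
\[
2\tr a=\sum_j\Bigl(a_j+\frac{m^2}{a_j}\Bigr)+O(\theta^2)=4m+\sum_j\frac{(a_j-m)^2}{a_j}+O(\theta^2)=4m+O(\theta^{3/2}).
\]
Now use \eqref{dPsi} and $\av\sA=m+O(\theta^2)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Pdensity}]
Put $\tilde f_\eta:=(\theta\eta)^{-1}\Psi(\eta,\sqrt{\theta\eta})$, so that $0\le\tilde f_\eta\le f_\eta$. Because $s^{-2}\Psi$ decreases in $s$, Lemma \ref{Lflow} gives $\frac d{d\eta}\tilde f_\eta\le C\theta^{1/2}/\eta$ for good $z$. Integrating from $\eta$ to $\eta_0$, and using \eqref{dPsi} and Lemma \ref{Linit},
\begin{equation}\label{lower}
\tilde f_\eta(z)\ge\tilde f_{\eta_0}(z)-C\ell\theta^{1/2}\ge f(z)-o(1).
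\end{equation}

Choose $0\le\psi\le1$ equal to $1$ on $\cD_\kappa$, supported in $\cD_{\kappa/2}$, and with bounded second derivatives. On its support, $0\le\Phi_{\eta_0}-\Phi_\eta=2n\int_\eta^{\eta_0}\av\sA\le Cn\eta_0$. Integrating \eqref{mass} by parts, we obtain
\[
\int\psi f_\eta=\int\psi f_{\eta_0}+O(\eta_0)=\int\psi f+o(1).
\]
The points that are not good have area $o(1)$, and $f$ is bounded. So this and \eqref{lower} imply
\[
\int\psi\,\bigl(|f_\eta-f|+(f_\eta-\tilde f_\eta)\bigr)\,dz=o(1).
\]

Finally, let $x_j\ge0$ be the eigenvalues of $\sA\sB/n$, and let $r:=n\theta\eta\ge\theta K_0\to\infty$. Then
\[
f_\eta-\tilde f_\eta=\sum_j\bigl(x_j-r^{-1}\log(1+rx_j)\bigr).
\]
Each term is nonnegative. Since $\log(1+u)\le\sqrt u$, each term is also at least $x_j/2-1/(2r)$. Hence $n^{-1}\|\sA^{1/2}\sB^{1/2}\|^2=\max_jx_j\le2(f_\eta-\tilde f_\eta)+1/r$.
\end{proof}

\section{Proof of Proposition \ref{Pgauss}}\label{Sgauss}

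Write $Y=D+\sqrt t\,W$, where $D:=M+\sqrt{1-t}\,X-z_n$. The Gaussian entries have variance $\tau:=K_2/n^2$. Let $Y=U\Sigma V^*=\sum_a\sigma_au_av_a^*$ be a singular value decomposition. Let $U_\circ,V_\circ,\Sigma_\circ$ be the parts belonging to the $N$ smallest singular values.

Proposition \ref{Plocal} implies that w.o.p., uniformly for $N\le a\le K_2$,
\begin{equation}\label{count}
\sigma_a=(1+o(1))\frac{\pi a}{2nm},\qquad \sum_{b>a}\sigma_b^{-2}\le\frac{Cn^2}a .
\end{equation}
Indeed, the Poisson integral of the measure $a^{-1}\sum_{b,\pm}\delta_{\pm n\sigma_b/a}$ tends to $2m$ at every point of the positive imaginary axis. So this measure converges vaguely to $2m/\pi$ times Lebesgue measure. The second bound follows from $\av\sA\le C$ at $\eta=a/n$. The same estimates hold for $W$, with $m=1$.

\subsection{Decoupling the small singular values}

For increasing $y=(y_b)_{N<b\le N^4}$, let $\nu_y$ be the probability measure on $\{0<x_1<\dots<x_N<y_{N+1}\}$ with density proportional to
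\[
\prod_ax_a\prod_{a<a'}(x_{a'}^2-x_a^2)^2\prod_{a,b}(y_b^2-x_a^2)^2 .
\]

\begin{lemma}\label{Ldecouple}
The law of $Y$ is within $o(1)$ in total variation of the law of a matrix
\[
Y^\sharp=\sum_{b>N}\sigma_bu_bv_b^*+U_\circ O_1\Sigma_\circ O_2^*V_\circ^* .
\]
Given $U$, $V$ and $(\sigma_b)_{b>N}$, the matrices $O_1,O_2,\Sigma_\circ$ are independent, $O_1$ and $O_2$ are Haar unitaries, and $\Sigma_\circ$ has law $\nu_y$ with $y=(\sigma_b)_{N<b\le N^4}$.
\end{lemma}

\begin{proof}
Condition on $D$. With respect to Lebesgue and Haar measure, the density of $(\sigma,U,V)$ is proportional to
\[
\prod_a\sigma_a\prod_{a<b}(\sigma_b^2-\sigma_a^2)^2\,\exp\Bigl(-\frac{|\sigma|^2}\tau+\frac2\tau\Re\tr D^*U\Sigma V^*\Bigr).
\]
Define $F(\sigma):=\log\int\exp(2\tau^{-1}\Re\tr D^*U\Sigma V^*)\,dU\,dV$ for $\sigma\in\mathbb R^n$. This function is convex, and invariant under permutations and sign changes of the coordinates. Its partial derivatives
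\[
F_a=2\tau^{-1}\,\E(\Re\,u_a^*Dv_a\mid\sigma,D)
\]
therefore satisfy $0\le F_1\le\dots\le F_n$ at increasing positive $\sigma$. We claim that
\begin{equation}\label{Gamma}
\Gamma:=\sum_{a\le N}\sigma_aF_a\to0\quad\text{in probability}.
\end{equation}

The derivative of $\sC_{ji}$ in $\bar Y_{ij}$ is $\sA_{ii}\sB_{jj}$. Gaussian integration by parts thus gives $\E\tr(Y-D)\sC=K_2\E\av\sA^2$. With $\psi_\eta(x):=x/(x^2+\eta^2)$, this reads
\[
\frac\tau2\,\E\sum_a\psi_\eta(\sigma_a)F_a=n-n\eta\,\E\av\sA-K_2\,\E\av\sA^2 .
\]
Subtract the identities for $\eta=K_1/n$ and for $2\eta$. Proposition \ref{Plocal} gives
\[
\frac\tau2\,\E\sum_a(\psi_\eta-\psi_{2\eta})(\sigma_a)F_a\le C\bigl(K_1+K_2K_1^{-1/20}\bigr).
\]
All terms on the left are nonnegative. On the event \eqref{count}, we have $\sum_{a>N}(\psi_\eta-\psi_{2\eta})(\sigma_a)\ge cn$ and $\Gamma\le CN^2F_N/n$. The expectation of $\Gamma$ on that event is therefore at most $CN^2(K_1/K_2+K_1^{-1/20})=o(1)$. This proves \eqref{Gamma}.

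Let $\sigma^0$ be $\sigma$ with its first $N$ coordinates set to zero. Convexity and evenness give $0\le F(\sigma)-F(\sigma^0)\le\Gamma$. The conditional law of $(U,V)$ given $\sigma$ is an exponential family. Its relative entropy with respect to the member with parameter $\sigma^0$ is $\Gamma-F(\sigma)+F(\sigma^0)\le\Gamma$. By Pinsker's inequality we may replace it by that member. The new law does not depend on $\Sigma_\circ$, and it is invariant under $(U_\circ,V_\circ)\mapsto(U_\circ O_1,V_\circ O_2)$.

Given $(\sigma_b)_{b>N}$, the density of $\Sigma_\circ$ with respect to $\nu_y$ is proportional to
\[
e^{F(\sigma)-F(\sigma^0)}\cdot\prod_{a\le N}\Bigl(e^{-\sigma_a^2/\tau}\prod_{b>N^4}(1-\sigma_a^2/\sigma_b^2)^2\Bigr).
\]
By \eqref{count}, the product over $a$ is $1-O(N^3/K_2+1/N)$ throughout the support of $\nu_y$. The first factor is at least $1$. So the normalized density is at most $(1+o(1))e^\Gamma$, and the total variation distance is at most $\E\min(1,\Gamma)+o(1)=o(1)$.
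\end{proof}

\begin{lemma}[Hard edge]\label{Lhard}
For each fixed $k$, the vectors $(nm\sigma_a(Y))_{a\le k}$ and $(n\sigma_a(W))_{a\le k}$ have the same limit in law. Moreover $\max_{a\le N}a/(n\sigma_a(Y))$ is bounded in probability.
\end{lemma}

\begin{proof}
The function $\log(y^2-x^2)$ has a positive mixed derivative for $0<x<y$, and the set of increasing vectors is closed under coordinatewise maxima and minima. Hence for $y\le y'$ the densities $p,p'$ of $\nu_y,\nu_{y'}$ satisfy
\[
p(x)p'(x')\le p(x\wedge x')\,p'(x\vee x').
\]
This inequality implies that $\nu_{y'}$ stochastically dominates $\nu_y$ \cite[Theorem 2.2]{KR}. Also, multiplying $y$ by a constant multiplies a sample from $\nu_y$ by the same constant.

The last paragraph of the preceding proof applies to $W$, with $F=0$ and $\tau=1/n$. By \eqref{count}, the vectors $y$ belonging to $mY$ and to $W$ agree up to factors $1+o(1)$. So, up to $o(1)$ in total variation, $(m\sigma_a(Y))_{a\le N}$ lies stochastically between $(1\pm o(1))(\sigma_a(W))_{a\le N}$. The vector $(n\sigma_a(W))_{a\le k}$ converges in law, to the square roots of the first $k$ points of a rescaled Bessel process \cite{For}. This proves the first claim. The second follows from Lemma \ref{Asmall}.
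\end{proof}

This proves part (i) of the proposition. From now on assume \eqref{hyp}, and put $\eta:=N/n$ and $\zeta:=w/\sqrt n$.

\subsection{Reduction to an $N$ by $N$ determinant}

Let $Q:=\sum_{b>N}\sigma_b^{-1}v_bu_b^*$. By Schur's formula, wherever $1-\zeta Q$ is invertible, $\det(Y-\zeta)$ is a nonvanishing factor times
\begin{equation}\label{schur}
\det\bigl(\Sigma_\circ-\eta\,\mathcal Z(w)\bigr),\qquad \mathcal Z(w):=\eta^{-1}\zeta\,U_\circ^*(1-\zeta Q)^{-1}V_\circ .
\end{equation}
Put $T:=\mathcal Z'(0)=\sqrt n\,U_\circ^*V_\circ/N$.

\begin{lemma}\label{Llinear}
For fixed $L$, with probability $1-o(1)$, the matrix $1-\zeta Q$ is invertible for $|w|\le L$, and
\[
\sup_{|w|\le L}\|\mathcal Z(w)-wT\|_2=o(1),\qquad \|T\|=o(1),\qquad \|T\|_2=O(1).
\]
\end{lemma}

\begin{proof}
Let $Z(w):=\zeta\sA^{1/2}(1-\zeta\sC)^{-1}\sB^{1/2}$ and $S:=Z'(0)$. By \eqref{hyp} and Lemma \ref{Achart}, with probability $1-o(1)$ the function $Z$ is defined for $|w|\le L$, and
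\[
\|Z(w)-wS\|_2=o(1),\qquad \|S\|=o(1),\qquad \|S\|_2=O(1).
\]
Write $Q=\sC+\sB^{1/2}E\sA^{1/2}$, where
\[
E=\sum_{b>N}\frac\eta{\sigma_b}v_bu_b^*-\sum_{a\le N}\frac{\sigma_a}\eta v_au_a^* .
\]
By \eqref{count}, $\|E\|\le C$. Thus $1-EZ$ is invertible, hence so is $1-\zeta Q$, and
\[
\zeta\sA^{1/2}(1-\zeta Q)^{-1}\sB^{1/2}=Z(1-EZ)^{-1}.
\]
It follows that
\[
\mathcal Z=\Lambda\,U_\circ^*Z(1-EZ)^{-1}V_\circ\,\Lambda,\qquad \Lambda:=(1+\Sigma_\circ^2/\eta^2)^{1/2}.
\]
Here $\|\Lambda\|\le C$, and $\|Z(1-EZ)^{-1}-Z\|_2\le C\|Z\|\,\|Z\|_2=o(1)$. The lemma follows.
\end{proof}

The conclusions of Lemma \ref{Llinear} involve only $Q$ and the ranges of $U_\circ$ and $V_\circ$. We may therefore replace $Y$ by $Y^\sharp$, and regard $\mathcal Z$ as fixed while $O_1$, $O_2$ and $\Sigma_\circ$ vary.

\begin{lemma}\label{Lintensity}
We have $m^2\|T\|_2^2-f(z_n)\to0$ in probability.
\end{lemma}

\begin{proof}
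Fix $L$, and let $p_a(\eta'):=\eta'/(\sigma_a^2+\eta'^2)$. Then
\[
f_{\eta'}=\frac1n\sum_{a,b}p_a(\eta')\,p_b(\eta')\,|u_a^*v_b|^2 .
\]
By \eqref{count}, $c/\eta\le p_a(\eta)\le1/\eta$ for $a\le N$, while $p_b(\eta/L)\le Cp_b(\eta)/L$ for $b>N$. In particular, varying $O_1$ and $O_2$ changes $f_\eta$ by at most a constant factor. Also $f_{\eta/L}\le L^2f_\eta$. So by \eqref{hyp} and bounded convergence, the average of $f_{\eta/L}$ over $O_1,O_2$ is $f(z_n)+o(1)$ in probability.

We compute this average. By Proposition \ref{Plocal},
\[
P:=\frac1n\sum_{a\le N}p_a(\eta/L)=m+O(1/L)+o(1).
\]
The terms with $a,b\le N$ contribute exactly $P^2\|T\|_2^2$. In the terms with $a\le N<b$, averaging replaces $p_a(\eta/L)$ by $nP/N\le Cp_a(\eta)$. These terms therefore contribute $O(f_\eta/L)$, as do those with $b\le N<a$. The remaining terms contribute $O(f_\eta/L^2)$. Let $n\to\infty$ and then $L\to\infty$.
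\end{proof}

\begin{proof}[Proof of Proposition \ref{Pgauss}(ii)]
By \eqref{schur}, the points $\sqrt n(\lambda_j-z_n)$ for $Y^\sharp$ in a fixed disk are the zeros of
\[
G(w):=\det\bigl(1-N\mathcal Z(w)\,\Xi\bigr),\qquad \Xi:=O_2(n\Sigma_\circ)^{-1}O_1^* .
\]
Let $G_k$ be obtained by keeping only the $k$ largest singular values of $\Xi$. Apply Lemmas \ref{Adet}, \ref{Lhard} and \ref{Llinear}, and pass from $L^2$ bounds to locally uniform ones by Cauchy's formula. We find that $G$ is tight as a random holomorphic function, and that $G-G_k$ is small in probability, uniformly in large $n$, when $k$ is large.

Let $o_a$ and $o'_b$ be the columns of $O_1$ and $O_2$. Then $G_k$ is the determinant of the $k$ by $k$ matrix with entries
\[
\delta_{ab}-(n\sigma_a)^{-1}N\,o_a^*\mathcal Z(w)o_b' .
\]
Since $\E|No_a^*Zo'_b|^2=\|Z\|_2^2$ for any fixed $Z$, we may replace $\mathcal Z(w)$ by $wT$. As $\|T\|\to0$, we have $\|T^*T\|_2\to0$, and so $N(o'_b)^*T^*To'_{b'}-\delta_{bb'}\|T\|_2^2\to0$ in probability. Conditioning on $O_2$ now shows that the $No_a^*To'_b$ are asymptotically independent complex Gaussians of variance $\|T\|_2^2$, independent of $\Sigma_\circ$.

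By Lemmas \ref{Lhard} and \ref{Lintensity}, the function $G_k(w/\sqrt{f(z_n)})$ therefore converges in law to
\[
\det\bigl(\delta_{ab}-w\,\gamma_{ab}/s_a\bigr)_{a,b\le k}.
\]
Here the $\gamma_{ab}$ are independent standard complex Gaussians, and $(s_a)$ is independent of them and has the limiting law of $(n\sigma_a(W))$.

The same argument applies to $\det(1-wW^{-1}/\sqrt n)$, with $N$ replaced by $n$ and $T=I/\sqrt n$, because the law of $W$ is invariant under left and right unitary multiplication. It gives the same limit for every $k$. Hence this function and $G(w/\sqrt{f(z_n)})$ have the same limit in law. Both equal $1$ at the origin, so by Hurwitz's theorem their zeros have the same limit in law. The zeros of the former are the points of $\xi_W(0,1)$.
\end{proof}

\section{Proof of Proposition \ref{Pcompare}}\label{Scompare}

The Gaussian component $W$ is complex even when $X$ is real. To compare the two, we show that singular vectors with small singular values are nearly orthogonal to their complex conjugates. In this section $k=1$.

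\subsection{The exceptional set}

With $\sA^0$ and $\sC^0$ as in Lemma \ref{Linit}, let
\[
\gamma(z):=n^{-1/2}\bigl(\|\bar\sC^0-\varpi\sC^0\|_2+\|\bar\sA^0-\sA^0\|_2\bigr).
\]
This function is Lipschitz on the bulk.

\begin{lemma}\label{Lstrip}
The set $\{z\in\cD_\kappa:\gamma(z)<\gamma_0\}$ has area $O(\gamma_0)$.
\end{lemma}

\begin{proof}
We have
\[
Y_0^T-\varpi Y_0^*=\bigl[(\bar\sC^0-\varpi\sC^0)+\varpi Y_0^*(H-\bar H)\bigr]\bar H^{-1}.
\]
Suppose $\gamma(z)<\gamma_0$. After changes of rank at most $n/20$, the matrices $\bar\sC^0-\varpi\sC^0$ and $H-\bar H$ have norm $O(\gamma_0)$, while $Y_0^*$ and $\bar H^{-1}$ have norm $O(1)$. So the left side is within rank $n/5$ of a matrix of norm $O(\gamma_0)$. For two such points $z,z'$, the left sides differ by the scalar $(z-z')-\varpi\overline{(z-z')}$, which must then be $O(\gamma_0)$. The real-linear map $\zeta\mapsto\zeta-\varpi\bar\zeta$ has norm at least $1$. The set therefore lies in a strip of width $O(\gamma_0)$.
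\end{proof}

We take $\mathcal B_n$ to be this set, with $\gamma_0>0$ fixed and small enough.

\subsection{Singular vectors and their conjugates}

\begin{lemma}\label{Lconj}
Let $z,z'=z_n+O(n^{-1/2})$ with $z_n\in\cD_\kappa\setminus\mathcal B_n$, and let $\eta=K_3/n$. Then
\[
\E\av{\sA(z,\eta)\,\overline{\sA(z',\eta)}}\le\ell^CnK_3^{-3}.
\]
\end{lemma}

\begin{proof}
Put $\cV:=n^{-1}\tr\bigl(|R(z,\eta)|\,\overline{|R(z',\eta)|}\bigr)$, which dominates the quantity to be bounded. For $\eta\le\eta_1,\eta_2\le\eta_0$, let $R:=R(z,\eta_1)$ and $R':=\overline{R(z',\eta_2)}$. Let $E_1,E_2$ be the projections onto the two halves of $\C^{2n}$, and set
\[
\Theta:=RE_aR',\qquad t_{ab}:=n^{-1}\tr\Theta E_b .
\]
The matrices $|R|$ and $|R'|$ commute with $E_a$ and decrease in $\eta_1,\eta_2$. So $\||R|^{1/2}E_a|R'|^{1/2}\|_2^2\le n\cV$, and
\begin{equation}\label{Theta}
|t_{ab}|\le\cV,\qquad \|\Theta\|_2\le\frac{\sqrt{n\cV}}\eta,\qquad |u^*\Theta v|\le\sqrt{n\cV}\,\||R|^{1/2}u\|\,\||R'|^{1/2}v\| .
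\end{equation}

Insert \eqref{resid} for the factor $R$ in $t_{ab}$, and apply \eqref{cum} to $\mathcal K$. Estimates (a)--(c) in the proof of Lemma \ref{Lsce} hold w.o.p.\ with $K=K_3$. All quantities are polynomially bounded, so no cutoff is needed. The terms are as follows.
\begin{itemize}
\item Derivatives of $R$ that produce diagonal entries cancel $\mathcal S$.
\item Derivatives of $R'$ that produce diagonal entries of $\Theta$ carry the weight $\E X_{ij}^2$ or its conjugate. They replace $(\mathcal K-\mathcal S)\Theta$ by $(\varpi t_{a2}E_1+\bar\varpi t_{a1}E_2)R'$.
\item The other derivatives of $R$ and $R'$ produce two entries between row $i$ and column $j$. Their sum is at most $Cn^{-2}\|\Theta\|_2(\|R\|_2+\|R'\|_2)\le CK_3^{-3/2}\sqrt{n\cV}$.
\item Derivatives of $\hat R$ contribute at most $\ell^CK_3^{-1}n^{-1}\|\Theta\|_2\le\ell^CK_3^{-2}\sqrt{n\cV}$.
\item The remainders in \eqref{cum}, and the deviations of the second moments from $1/n$ and $\varpi/n$, contribute at most $\ell^Cq^{-1}\sqrt{n\cV}$. Indeed, each such term has exactly one factor containing $\Theta$, which is bounded by \eqref{Theta}. The other factors are bounded by (a)--(c).
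\end{itemize}
With $u_{cb}:=n^{-1}\tr\hat RE_cR'E_b$, we conclude that
\begin{equation}\label{linsys}
\E\bigl(t_{ab}+\varpi t_{a2}u_{1b}+\bar\varpi t_{a1}u_{2b}\bigr)=\E u_{ab}+O\bigl(1+\ell^CK_3^{-3/2}\sqrt{n\E\cV}\bigr).
\end{equation}

By Proposition \ref{Plocal} and Lemma \ref{Lsce}, w.o.p.\ $u_{cb}=u^0_{cb}+O(\ell\eta_0)$, where $u^0_{cb}:=n^{-1}\tr R^0E_c\bar R^0E_b$ is evaluated at $z_n$. Explicitly,
\[
u^0_{11}=\av{\sA^0\bar\sA^0},\qquad u^0_{22}=\av{\sB^0\bar\sB^0},\qquad u^0_{12}=\overline{u^0_{21}}=-\beta,\qquad \beta:=\av{\sC^0(\sC^0)^T}.
\]
So \eqref{linsys} is a linear system for $(\E t_{a1},\E t_{a2})$, with an additional error $O(\ell\eta_0\E\cV)$. Its determinant is
\[
\Delta:=|1-\varpi\beta|^2-|\varpi|^2u^0_{11}u^0_{22}.
\]
Let $\alpha:=\av{(\sA^0)^2}=\av{(\sB^0)^2}\ge m^2$. Then $0\le u^0_{22}\le\alpha$ and $u^0_{11}=\alpha-\|\bar\sA^0-\sA^0\|_2^2/(2n)$. By \eqref{stoch},
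\[
1-\Re\varpi\beta\ge\alpha+\|\bar\sC^0-\varpi\sC^0\|_2^2/(2n).
\]
Hence $\Delta\ge c\gamma(z_n)^2\ge c\gamma_0^2$, and the system can be solved with bounded coefficients.

Now expand $\cV$ over pairs of dyadic scales using \eqref{ward}. A pair with both scales at most $\eta_0$ contributes $t_{11}+t_{22}$. Every other term is $O(1/\eta_0)$ w.o.p. Thus
\[
\E\cV\le\ell^C\bigl(\eta_0^{-1}+\eta_0\E\cV+K_3^{-3/2}\sqrt{n\E\cV}\bigr).
\]
Since $\ell^C\eta_0\to0$, this gives $\E\cV\le\ell^CnK_3^{-3}$.
\end{proof}

\subsection{Interpolation}

\begin{proof}[Proof of Proposition \ref{Pcompare}]
Consider $X^{(u)}$ for $0\le u\le t$. We have $|R(\eta_*)|\le K_0^2|R(K_0/n)|$. So by Proposition \ref{Plocal} and \eqref{ward}, w.o.p.\ the entries of $R$ at $\eta\in\{\eta_*,2\eta_*\}$ are $O(K_0^3)$, and $\|\sC\|_2^2\le CK_0^3n^2$. The first three derivatives of $F$ in any entry are therefore $O(K_0^C)$, and this persists when the entry is changed by $O(1/q)$.

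Differentiate $\E F(X^{(u)})$ in $u$. Use Gaussian integration by parts for $W$, and \eqref{cum} for $X$. The terms containing $\partial\bar\partial F$ cancel up to the deviations of the variances from $1/n$, leaving
\begin{equation}\label{interp}
\frac d{du}\E F(X^{(u)})=-\Re\frac\varpi n\sum_{i,j}\E\,\partial_{ij}^2F+O(nK_0^C/q).
\end{equation}
Since $\partial_{ij}\Phi_\eta=\sC_{ji}$ and $\partial_{ij}^2\Phi_\eta=-\sC_{ji}^2$, the sum is a bounded combination of traces $\tr\sC\sC'^T$. Here $\sC$ and $\sC'$ are taken at points $z,z'=z_n+O(n^{-1/2})$.

Split $\sC$ and $\sC'$ according to whether the singular value of $Y$ exceeds $\eta=K_3/n$. By Proposition \ref{Plocal}, the parts above $\eta$ have squared Hilbert--Schmidt norm $O(n^2/K_3)$. Let $U_1$ and $U_1'$ consist of the left singular vectors below $\eta$. Then
\[
|\tr\sC\sC'^T|\le CK_0^3n^2\bigl(K_3^{-1/2}+\|U_1^*\bar U_1'\|\bigr).
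\]
Since $U_1U_1^*\le2\eta\sA(z,\eta)$, Lemma \ref{Lconj} gives
\[
\E\|U_1^*\bar U_1'\|^2\le4\eta^2n\,\E\av{\sA(z,\eta)\overline{\sA(z',\eta)}}\le\ell^C/K_3 .
\]
Integrating \eqref{interp} over an interval of length $t=K_2/n$ gives
\[
|\E F(X)-\E F(X^{(t)})|\le K_2K_0^C\bigl(K_3^{-1/2}+q^{-1}\bigr)\to0 .\qedhere
\]
\end{proof}

\appendix

\section{Three auxiliary lemmas}

\begin{lemma}[Random determinants]\label{Adet}
Let $\Xi=\sum_{a\le N}t_ao'_ao_a^*$, where $(o_a)$ and $(o'_a)$ are independent Haar orthonormal bases of $\C^N$ and $0\le t_a\le L/a$ are deterministic. Let $\Xi_k$ be the sum over $a\le k$. For every deterministic $Z$,
\begin{align*}
\E|\det(1-NZ\Xi)|^2&\le\exp(81L^2\|Z\|_2^2),\\
\E|\det(1-NZ\Xi)-\det(1-NZ\Xi_k)|^2&\le k^{-1}\exp(81L^2\|Z\|_2^2).
\end{align*}
\end{lemma}

\begin{proof}
Expand
\[
\det(1-NZ\Xi)=\sum_{I}(-N)^{|I|}\,t_I\det(o_a^*Zo'_b)_{a,b\in I},\qquad t_I:=\prod_{a\in I}t_a .
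\]
Different sets $I$ give orthogonal terms, by invariance under the phases of the $o_a$. For $|I|=j$, unitary invariance on the $j$th exterior power shows that the minor has second moment $\binom Nj^{-2}e_j$. Here $e_j\le\|Z\|_2^{2j}/j!$ is the $j$th elementary symmetric function of the eigenvalues of $Z^*Z$. Also $N^j/\binom Nj\le e^jj!$. The product formula for $\sinh$ gives
\[
\sum_{|I|=j}t_I^2\le\frac{(\pi L)^{2j}}{(2j+1)!},\qquad \sum_{|I|=j,\ \max I>k}t_I^2\le\frac{L^2}k\cdot\frac{(\pi L)^{2j-2}}{(2j-1)!}.
\]
Now sum over $j$, using $(j!)^2\le(2j-1)!$ for $j\ge1$ and $e\pi<9$.
\end{proof}

\begin{lemma}[Small singular values of $W$]\label{Asmall}
The variable $\max_{a\le n}a/(n\sigma_a(W))$ is bounded in probability.
\end{lemma}

\begin{proof}
For $a=1$ we use $\Pr(n\sigma_1(W)\ge u)=e^{-u^2}$ \cite{Edelman}. For $1\le j\le n/2$, delete $j$ rows of $W$, and let $d_i$ be the distance from a remaining row to the span of the other remaining rows. Interlacing and the negative second moment identity \cite[Lemmas A.1 and A.4]{TVK} give $\sigma_{2j}(W)^{-2}\le j^{-1}\sum_id_i^{-2}$. Each $nd_i^2$ is a Gamma variable of shape $j+1$, so $\E(nd_i^2)^{-j}=1/j!$. By Minkowski's inequality, the $L^j$ norm of $\sigma_{2j}(W)^{-2}$ is at most $en^2/j^2$. Hence
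\[
\Pr\bigl(\sigma_{2j}(W)^{-2}>Len^2/j^2\bigr)\le L^{-j}.
\]
Sum over $j$, and use monotonicity for odd indices.
\end{proof}

The next proof uses a point selection argument familiar from the regularity theory of harmonic maps.

\begin{lemma}[Linearization]\label{Achart}
Let $Y$ be a deterministic $n$ by $n$ matrix, let $\eta>0$, and let $f$ be a bounded number, all depending on $n$. Put $\zeta=w/\sqrt n$, and let $S(w)$ be the matrix $n^{-1/2}\sA^{1/2}\sB^{1/2}$ formed from $Y-\zeta$. Suppose that, for a fixed $L$,
\[
\int_{|w|<4L}\bigl(\|S(w)\|^2+\bigl|\|S(w)\|_2^2-f\bigr|\bigr)\,dw\to0 .
\]
Let $Z(w):=\zeta\sA^{1/2}(1-\zeta\sC)^{-1}\sB^{1/2}$, with $\sA,\sB,\sC$ formed from $Y$. Then for large $n$ the inverse exists for $|w|\le L$, and
\[
\sup_{|w|\le L}\|Z(w)-wS(0)\|_2\to0,\qquad \|S(0)\|\to0,\qquad \|S(0)\|_2^2-f\to0 .
\]
\end{lemma}

\begin{proof}
For a holomorphic $n$ by $2n$ matrix $\mathcal M(w)$ of full rank, let $\Pi$ be the projection onto its kernel. The singular values of $(\mathcal M\mathcal M^*)^{-1/2}\mathcal M'\Pi$ do not change if $\mathcal M$ is multiplied on the left by an invertible holomorphic matrix, or on the right by a constant unitary. For $\mathcal M=[\,Y-\zeta,\ \eta\,]$ they are the singular values of $S(w)$.

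Multiply $\mathcal M$ on the right by the adjoint of the unitary matrix with block rows
\[
\eta^{-1/2}\sA^{1/2}[\,Y,\ \eta\,]\qquad\text{and}\qquad\eta^{-1/2}\sB^{1/2}[\,\eta,\ -Y^*\,].
\]
The result is $(1-\zeta\sC)\,\eta^{1/2}\sA^{-1/2}[\,1,\ -Z(w)\,]$. Hence $S(w)$ has the same singular values as
\[
(1+ZZ^*)^{-1/2}\,Z'\,(1+Z^*Z)^{-1/2}.
\]
In particular $\|Z'\|\le(1+\|Z\|^2)\|S\|$. Since $\mathcal M$ has full rank, $1-\zeta\sC$ can become singular only where $Z$ is unbounded. Thus $Z$ exists along a ray from the origin, with $\|Z\|\le\tan\int\|S\|\,|dw|$, as long as this integral is less than $\pi/2$. The same holds with any other center in place of the origin.

Choose $w_0$ maximizing $(4L-|w|)\|S(w)\|$. Put $b:=\|S(w_0)\|$, which is positive, and
\[
r_0:=(4L-|w_0|)/2,\qquad r:=\min(r_0,1/(8b)).
\]
On $|w-w_0|\le r$ we have $\|S\|\le2b$. So the function $Z$ centered at $w_0$ satisfies $\|Z\|\le1$ and $\|Z'\|\le2\|S\|$ there. Since $\|Z'\|^2$ is subharmonic,
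\[
\pi r^2b^2\le4\int_{|w|<4L}\|S\|^2\,dw\to0 .
\]
Hence $r=r_0$ for large $n$, and $r_0b\to0$. By the choice of $w_0$, $\|S\|\to0$ uniformly on $|w|\le3L$.

Return to the center $0$. On $|w|\le3L$ we now have $\|Z\|\to0$, and therefore $\|Z'\|_2^2=(1+o(1))\|S\|_2^2$. Write $Z'(w)=\sum_jS_jw^j$, so that $S_0=S(0)$. Averaging $\|Z'\|_2^2$ over the disk of radius $r$ gives
\[
\sum_{j\ge0}\frac{r^{2j}}{j+1}\|S_j\|_2^2=f+o(1)\qquad\text{for } r=2L\text{ and } r=3L.
\]
Subtracting these two relations shows that the sum over $j\ge1$ tends to zero for $r=2L$. So $\|S_0\|_2^2-f\to0$, and $\|Z'(w)-S_0\|_2\to0$ uniformly for $|w|\le L$.
\end{proof}

\end{document}
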